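# When does the spacetime Bartnik mass vanish?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We answer the strict positivity question for Bartnik's quasi-local mass of general initial data, under both standard nondegeneracy conditions. If extensions are only required to contain no apparent horizon, as Bartnik proposed, the mass is zero whenever it is defined. If the boundary is required to be outer-minimizing, as Bray proposed, the mass is strictly positive unless the region lies in a flat spacetime or a pp-wave. Both results hold in every dimension $n\ge3$, without a spin assumption, and allow corners. In dimension three, all sufficiently small balls in a pp-wave do have zero mass. We also obtain a rigidity theorem for the Jang–Wood positive mass theorem with corners.

## 1. Introduction

### 1.1 Setting

Throughout, $n\ge 3$ and manifolds are connected and orientable. An initial data set $(M^n,g,k)$ has densities
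$$\mu=\tfrac12\big(R_g+(\operatorname{tr}k)^2-|k|^2\big),\qquad J=\operatorname{div}k-d\operatorname{tr}k .$$
The dominant energy condition (DEC) is $\mu\ge|J|$. *Asymptotically flat* (AF) means one-ended with the decay assumed in [JW, Theorem 1.3].

Data are smooth, except that we allow a *corner* along a hypersurface $\Sigma$ bounding a compact region. There the data are smooth up to $\Sigma$ from inside $(-)$ and outside $(+)$, the induced metrics agree, and
$$\operatorname{tr}_\Sigma k_-=\operatorname{tr}_\Sigma k_+,\qquad H_--H_+\ge\big|(k_-(\nu,\cdot)-k_+(\nu,\cdot))|_{T\Sigma}\big|. \tag{1.1}$$
Jang and Wood [JW] proved that complete AF data with such a corner and the DEC satisfy $E\ge|P|$. We write $m(M)=\sqrt{E^2-|P|^2}$.

A main purpose of corner theorems is quasi-local mass. Let $(\Omega,g,k)$ be a smooth compact initial data set with nonempty boundary, satisfying the DEC. An *extension* of $\Omega$ is a complete AF data set $M\supset\Omega$ without boundary that satisfies the DEC. It may have a corner disjoint from the interior of $\Omega$, for example along $\partial\Omega$. Its *enclosing area* is
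$$A(M)=\inf\{|\partial\mathcal U| : \mathcal U\supset\Omega\text{ bounded, of finite perimeter}\}\in(0,|\partial\Omega|].$$

The Bartnik mass [B1] is the infimum of $m(M)$ over extensions satisfying a condition meant to stop $\Omega$ from being hidden behind a small neck. There are two standard choices.

* $m_{\rm AH}(\Omega)$: the extension contains no apparent horizon. An apparent horizon is a smooth boundary of a bounded open set on which one of the expansions $\theta^\pm=H\pm\operatorname{tr}_\Sigma k$ vanishes identically. This is Bartnik's proposal for general data [B2]; see [Mc, §3.4] and [HL, Definition 7.4].
* $m_{\rm OM}(\Omega)$: the boundary is outer-minimizing, that is, $A(M)=|\partial\Omega|$. This is Bray's condition [Br], [B3].

By [JW] both masses are nonnegative. *Bartnik's strict positivity conjecture*, as it is called in [HL], asserts that the mass vanishes only for Minkowskian regions.

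### 1.2 What was known

For $n=3$ and time-symmetric regions and extensions, Huisken and Ilmanen [HI] proved that zero Bartnik mass implies local flatness.

For general data, the lower bounds I know of rely on trapped surfaces. Andersson, Khuri, Mars and Simon [AKMS] prove positivity of a Bartnik-type mass for domains that are bounded by, or force, an apparent horizon. The spacetime Penrose inequalities [ABKK], [O] also start from a trapped boundary.

In the other direction, complete AF pp-wave data give non-flat regions of zero mass for $n>8$ [HL] and for $n>4$ [HZ]. No such complete data exist for $n=3$. Szabados [Sz] argued that pp-wave regions ought to have zero quasi-local mass. Huang and Lee [HL, §2] record this as open for the Bartnik mass.

Smooth complete data with $E=|P|$ lie in a pp-wave [HZ], [HH], [HKLZ]. With corners, rigidity was known under additional hypotheses: for $n=3$ [T], and for spin data with extra decay [KKL]. The general case is raised in [JW, §5].

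### 1.3 Results

**Theorem A.** *Let $M$ be an extension of $\Omega$ and let $m_0>0$. One can change the data outside an arbitrarily large compact set $K$, keeping the DEC and creating no corners, so that:*

1. *near infinity the data are time-symmetric Schwarzschild data of mass less than $m_0$;*
2. *every bounded open set with smooth boundary on which $\theta^+\le0$ everywhere, or $\theta^-\le0$ everywhere, is contained in $K$.*

*In particular, $m_{\rm AH}(\Omega)=0$ for every $\Omega$ that has a horizon-free extension.*

The same conclusion follows if one forbids only future horizons, or only horizons enclosing $\Omega$.

To state the positive result, let $\mathbf R$ be the algebraic curvature tensor given by the Gauss equation:
$$\mathbf R(Y,Z,Z,Y)=\mathrm{Rm}_g(Y,Z,Z,Y)+k(Y,Y)k(Z,Z)-k(Y,Z)^2 .$$

**Definition.** We call $(g,k)$ *pp-wave data* if there are a function $N>0$ and a vector field $X$ with $|X|\le N$ and
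$$\nabla X=-Nk,\qquad dN=-k(X,\cdot), \tag{1.2}$$
such that either $|X|<N$ and $\mathbf R=0$, or $|X|=N$ and $\mathbf R$ restricts to zero on $X^\perp$.

By (1.2), $N^2-|X|^2$ is constant and $X^\flat$ is closed. Hence the Lorentzian metric
$$\mathbf g=(|X|^2-N^2)\,dt^2+2X^\flat dt+g \tag{1.3}$$
induces $(g,k)$ on $\{t=0\}$, and $\partial_t$ is parallel. In the first case $\mathbf g$ is flat. In the second, $\partial_t$ is null and the wave fronts, which are the leaves of $X^\perp$, are flat. This is the definition of a pp-wave in [HH]. When $k=0$, pp-wave data are exactly the flat metrics.

**Theorem B.** *If $\Omega$ is not pp-wave data, there is $c(\Omega)>0$ such that every extension of $\Omega$ satisfies*
$$m(M)\ \ge\ c(\Omega)\,A(M)^{\frac{n-2}{n-1}} .$$
*In particular, $m_{\rm OM}(\Omega)>0$.*

This is a Penrose-type inequality with no trapped surface in its hypotheses. In the physical dimension the exception is necessary.

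**Theorem C.** *Let $n=3$, let $\Omega$ be pp-wave data, and let $p$ be an interior point. Then $m_{\rm OM}(B_r(p))=0$ for all small $r$. This remains true if only smooth extensions with strictly outer-minimizing $\partial B_r(p)$ are allowed.*

Thus, for $n=3$, small balls about a point have zero mass if and only if the data are pp-wave data near that point. Non-flat vacuum plane waves are examples.

**Corollary D.** *If complete AF data with a corner $\Sigma$ satisfy the DEC, (1.1) and $E=|P|$, then each component of $M\setminus\Sigma$ is pp-wave data.*

Theorem C is local, and I do not claim it for $n\ge4$. Corollary D does not address how the pairs $(N,X)$ match across $\Sigma$.

### 1.4 Method

Theorem A rests on one observation: on a round cylinder, a small second fundamental form can make both null expansions positive, on two different foliations.

Theorem B uses the Jang reduction of Schoen and Yau [SY]. Following Brendle and Wang [BW], we keep a capillary term and absorb it by shielding [LUY]. On the Jang graph we use minimal graphs as coordinates and discard a set of small perimeter. That step is the method of Wang and Zhang [WZ] for Riemannian stability, which extends Dong and Song [DS]; compare also [ABKK].

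The difficulty specific to the spacetime problem is that $\Omega$ may be boosted arbitrarily far relative to infinity. The Jang graphs then become vertical, and the Schoen–Yau identity loses control of one derivative. We recover it by adding a direction-dependent source to Jang's equation (Lemmas 5.2 and 6.1).

## 2. Preliminaries

We write $O_j(r^{a})$ for a quantity whose $i$-th derivatives are $O(r^{a-i})$ for $i\le j$. Besides standard elliptic theory, we use three results.

**(PMT)** Smooth complete one-ended data with the DEC have $E\ge0$, provided $g-\delta=O_\infty(r^{-a})$ and $k=O_\infty(r^{-a-1})$ for some $a>\frac{n-2}2$, and $\mu,J=O_\infty(r^{-n-1/2})$. See [SY], [EHLS] for $n\le7$, and [BW], [HKLZ] for all $n$.

**(Smoothing)** Complete AF data with the DEC and a corner (1.1) are a limit of corner-free AF data of class $C^{2,\alpha}\times C^{1,\alpha}$ with the DEC. The energy-momenta converge, the metrics converge uniformly on $M$, and the data converge in $W^{2,p}_{\rm loc}\times W^{1,p}_{\rm loc}$ away from $\Sigma$, with $p>n$. This is Steps 1–3 of the proof of [JW, Theorem 1.3], with the estimates in the proofs of Propositions 2.1, 2.6, 3.1 and 4.1 there.

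**(Density)** [EHLS, Theorem 18]. Corner-free AF data with the DEC are a limit, in the same sense, of data with $\mu>|J|$ and harmonic asymptotics. Such data satisfy
$$g=\delta+\dot g+O_2(r^{1-n}),\qquad k=\dot k+O_1(r^{-n}), \tag{2.1}$$
where $\dot g$ is even and homogeneous of degree $2-n$, and $\dot k$ is odd and homogeneous of degree $1-n$.

**Lemma 2.1.** *For each $\Lambda\ge1$ there is a smooth radial function $\psi\le0$ on $\{r\ge1\}\subset\mathbb R^n$, vanishing near $r=1$, with $\psi=-c_0+c_1r^{2-n}+O_\infty(r^{3/2-n})$ and the following property. Suppose*
$$\Lambda^{-1}\delta\le g\le\Lambda\delta,\qquad |g-\delta|+r|\partial g|+r|k|\le\Lambda/r,\qquad \mu-|J|\ge-\varepsilon\mathbf 1_{\{2\le r\le3\}},$$
*where $0<\varepsilon\le 1/(2c_0)$. Put $u=1+\varepsilon\psi$. Then $(u^{4/(n-2)}g,u^{2/(n-2)}k)$ satisfies the DEC. The inequality is strict on $\{r\ge2\}$ and wherever it was strict before.*

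*Proof.* The new densities satisfy
$$u^{\frac4{n-2}}(\mu'-|J'|)\ge\mu-|J|+\tfrac{2(n-1)}{n-2}\,u^{-1}(-\Delta u-|k||\nabla u|).$$
If $\psi'=-r^{1-n}p$ with $p,p'\ge0$, then
$$-\Delta\psi-|k||\nabla\psi|\ge\Lambda^{-1}r^{1-n}(p'-Cr^{-2}p),\qquad C=C(n,\Lambda).$$
Take $p=e^{-C/r}p_0$, so that the last bracket equals $e^{-C/r}p_0'$. Choose $p_0$ nondecreasing and zero near $1$, with $p_0'$ large on $[2,3]$, positive on $[2,\infty)$, and equal to $r^{-3/2}$ for large $r$. ∎

## 3. Proof of Theorem A

**Step 1: a computation on the cylinder.** Give $\mathbb R\times S^{n-1}$ the metric $dz^2+g_S$. Fix a nonconstant smooth function $\eta_1$ on the sphere and put
$$k_0=\frac{\Delta\eta_1}{n-1}\,g_S+d\eta_1\otimes dz+dz\otimes d\eta_1 .$$
Let $c_*>0$ be the mean value of $2|\nabla\eta_1|^2$, and solve $\Delta\eta_2=2|\nabla\eta_1|^2-c_*$.

Take $k=\varepsilon k_0$ and a graph $z=t+\eta$, where $\eta=O(\varepsilon)$ in $C^2$. Its unit normal is $(\partial_z-\nabla\eta)/\sqrt{1+|\nabla\eta|^2}$, so
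$$H=-\Delta\eta+O(\varepsilon^3),\qquad \operatorname{tr}_\Sigma k=\varepsilon\Delta\eta_1+2\varepsilon\langle\nabla\eta_1,\nabla\eta\rangle+O(\varepsilon^3).$$
Set $\eta_\pm=\pm\varepsilon\eta_1+\varepsilon^2\eta_2$. For both signs we obtain
$$\theta^\pm\big(\{z=t+\eta_\pm\}\big)=c_*\varepsilon^2+O(\varepsilon^3). \tag{3.1}$$

**Step 2: a rotationally symmetric end.** Rescale $M$ so that a very large coordinate sphere becomes $\{r=1\}$, and let $K$ be the region it bounds. On $\{1\le r\le5\}$ the data are as close as we like to $(\delta,0)$ in $C^2\times C^1$. Interpolate to $(\delta,0)$ across $\{2<r<3\}$ and apply Lemma 2.1. The DEC then holds, and the coordinate spheres with $1\le r\le5$ have $\theta^\pm>0$.

For $r\ge3$ we now have $k=0$ and $g=e^{2\phi(z)}(dz^2+g_S)$, where $z=\log r$. With $a=\phi'$,
$$e^{2\phi}R_g=(n-1)\big[(n-2)(1-a^2)-2a'\big]. \tag{3.2}$$
Near $z=\log4$ we have $R_g>0$ and $\frac12<a<1$.

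**Step 3: the neck.** Redefine $a$ smoothly for $z>\log4$, keeping (3.2) nonnegative, in the following order.

1. Bring $a$ down to $\frac12$, and keep that value on an interval $[z_0,z_0+3]$.
2. Decrease $a$ to $-\varepsilon^3$, and keep that value on an interval of length $L$.
3. Increase $a$ to $\frac12$ with $a'\le\frac14$, and keep that value on an interval $[z_1-3,z_1]$.
4. For $z\ge z_1$ solve $2a'=\vartheta_1(z)(n-2)(1-a^2)$, where $\vartheta_1$ rises from $0$ to $1$ on $[z_1,z_1+1]$.

All the transitions can be made on intervals of length bounded independently of $\varepsilon$ and $L$. For $z\ge z_1+1$ the metric is a Schwarzschild end of mass
$$\tfrac12e^{(n-2)\phi}(1-a^2)\le Ce^{-(n-2)\varepsilon^3L}. \tag{3.3}$$

Let $\vartheta(z)$ be a cutoff with uniformly bounded derivatives, supported in $[z_0+1,z_1-1]$ and equal to $1$ on $[z_0+2,z_1-2]$. For $r\ge3$ put $k=\varepsilon\vartheta e^\phi k_0$. On $[z_0,z_1]$ the bracket in (3.2) is at least $\frac14$, while $k$ contributes $O(\varepsilon)$ to $e^{2\phi}(\mu-|J|)$. So the DEC holds for small $\varepsilon$, uniformly in $L$.

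**Step 4: no new trapped surfaces.** On $\{r\ge1\}$ put $F_\pm=z-\vartheta(z)\eta_\pm$. These functions are proper and have no critical points. We claim that the level sets of $F_\pm$ have $\theta^\pm>0$.

For $r\ge3$, the quantity $e^\phi\theta^\pm$ equals the expansion in the cylinder data $(dz^2+g_S,\varepsilon\vartheta k_0)$ plus $(n-1)a\,dz(\nu)$, where $\nu$ is the cylinder unit normal. There are three cases.

* Where $\vartheta$ vanishes locally, the level sets are spheres and $a>0$.
* In the two transition intervals of $\vartheta$, we have $e^\phi\theta^\pm=\frac{n-1}2+O(\varepsilon)$.
* Where $\vartheta=1$, (3.1) and $a\ge-\varepsilon^3$ give $e^\phi\theta^\pm\ge c_*\varepsilon^2-C\varepsilon^3$.

Together with Step 2, this proves the claim for a small $\varepsilon$ independent of $L$.

Suppose a bounded open set $\mathcal U$ with smooth boundary meets $\{r>1\}$. At a maximum point of $F_\pm$ on $\overline{\mathcal U}\cap\{r\ge1\}$, the boundary $\partial\mathcal U$ touches a level set from inside, with the same outward normal. Hence $\theta^\pm(\partial\mathcal U)>0$ at that point. This proves assertion 2. Letting $L\to\infty$ in (3.3) gives assertion 1. ∎

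## 4. Reduction to the rest frame

Call smooth complete one-ended data *standard* if $\mu>|J|$ everywhere, $k$ has compact support, and
$$g=(1+c\,r^{2-n})\delta+O_\infty(r^{3/2-n}) \tag{4.1}$$
for some constant $c$.

**Proposition 4.1.** *Let $M$ be an extension of $\Omega$. There are standard data $(g_i,k_i)$ on $M$ whose energies and enclosing areas satisfy $\limsup E_i\le m(M)$ and $\liminf A_i\ge A(M)$. Moreover $g_i\to g$ uniformly on $\Omega$, and $(g_i,k_i)\to(g,k)$ in $W^{2,p}_{\rm loc}\times W^{1,p}_{\rm loc}$ on the interior of $\Omega$.*

*Proof.* The construction is an approximate form of the gluing in [CS]. Uniform convergence of metrics implies convergence of enclosing areas. So by (Smoothing) and (Density) we may start from data with $\mu>|J|$ and (2.1), whose energy-momentum $(E',P')$ is close to $(E,P)$. Choose $E''>\max(E',|P'|)$ close to $E$. Then $m''=(E''^2-|P'|^2)^{1/2}$ is close to $m(M)$.

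The Schwarzschild spacetime of mass $m''$, in isotropic coordinates $(t,\tilde x)$, has a boosted slice $t=\mathsf v\cdot\tilde x$, $|\mathsf v|<1$, with energy-momentum $(E'',P')$. In boosted coordinates this slice also has the form (2.1).

*Linear gluing.* Both pairs of leading terms are annihilated by the linearized constraint operator
$$\mathcal L(\dot g,\dot k)=\big(\tfrac12(\partial_i\partial_j\dot g_{ij}-\Delta\operatorname{tr}\dot g),\ \operatorname{div}\dot k-d\operatorname{tr}\dot k\big).$$
Interpolate from the first pair to the second with a radial cutoff in $\mathcal A=\{2<r<3\}$. Applying $\mathcal L$ gives an even pair $\mathcal S$, compactly supported in $\mathcal A$. Its integral is a positive multiple of $(E''-E',0)$.

Choose a radial $\rho\ge0$ in $C_c^\infty(\mathcal A)$ so that $\mathcal S-(\rho,0)$ has integral zero. By parity, this pair is orthogonal to all pairs (affine function, Killing field). These form the distributional kernel of $\mathcal L^*$ on $\mathcal A$. By Hahn–Banach in $C_0(\mathcal A)$, for any $\varepsilon>0$ there is a smooth pair $\mathcal C$, compactly supported in $\mathcal A$, with $|\mathcal S+\mathcal L\mathcal C-(\rho,0)|\le\varepsilon$.

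Rescale both data sets so that radius $R$ becomes radius $1$. Interpolate them with the same cutoff and add $R^{2-n}\mathcal C$. For large $R$ the result satisfies $\mu-|J|\ge-3\varepsilon R^{2-n}$ on $\mathcal A$. It is unchanged for $r\le2$. For $r\ge3$ it is a slice of the Schwarzschild spacetime of mass $m''R^{2-n}$.

*Bending.* Replace that slice by $t=\vartheta(|\tilde x|)\,\mathsf v\cdot\tilde x$. Here $\vartheta$ is a fixed compactly supported cutoff, equal to $1$ on a ball containing $\{r\le4\}$, with $s|\vartheta'(s)|\le1-|\mathsf v|$. This graph is uniformly spacelike in Minkowski space, so it is spacelike for large $R$. It is vacuum, and it is time-symmetric near infinity.

Parametrize it by a fixed chart that equals the boosted chart for $r\le4$ and equals $\tilde x$ near infinity. For $R\ge R(\varepsilon)$, Lemma 2.1 applies with $\Lambda$ independent of $\varepsilon$ and $R$. Scaling back, we obtain data with strict DEC, compactly supported $k$, asymptotics (4.1), and energy at most $m''+C\varepsilon+o(1)$ as $R\to\infty$. Smoothing on a compact set makes them standard.

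*Enclosing area.* The gluing and bending leave the metric unchanged for $r\le R$. Outside, it is equivalent to $\delta$ uniformly in $R$. Suppose $\mathcal U\supset\Omega$ is bounded, with new perimeter at most $|\partial\Omega|+1$. The isoperimetric inequality outside a Euclidean ball bounds the volume of $\mathcal U\cap\{r>R/2\}$ independently of $R$. Truncating $\mathcal U$ at a suitable radius in $(R/2,R)$ therefore adds at most $C/R$ to its perimeter. So the enclosing area drops by at most $C/R$. A diagonal argument finishes the proof. ∎

## 5. A quantitative positive mass theorem

### 5.1 Jang's equation with a source

Give $\mathbb V=\mathbb R\oplus TM$ the Lorentzian metric $-N^2+|X|^2$ and the metric connection
$$D_i(N,X)=\big(\partial_iN+k(e_i,X),\ \nabla_iX+Nk(e_i,\cdot)^\sharp\big),$$
where $e_i$ is a $g$-orthonormal frame. Equation (1.2) says that $(N,X)$ is parallel.

For a section $F$ of $\operatorname{Hom}(\mathbb V,TM)$, define a section $\operatorname{Div}F$ of $\mathbb V^*$ by
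$$(\operatorname{Div}F)(V)=\operatorname{div}(F(V))-\sum_i\langle F(D_iV),e_i\rangle. \tag{5.1}$$
Sizes of $F$ and $\operatorname{Div}F$ are measured with the positive metric $N^2+|X|^2$.

For a function $f$ put
$$N=\sqrt{1+|\nabla f|^2},\qquad w=\frac{\nabla f}N,\qquad \bar g=g+df^2,\qquad h=\frac{\nabla^2f}N,\qquad H=\operatorname{div}w,$$
$$S=h+k,\qquad q=S(w,\cdot),\qquad \Theta=H+\operatorname{tr}k-k(w,w).$$
Barred operators refer to $\bar g$. Norms and inner products of $h$, $S$ and one-forms are taken with $\bar g$. Writing $h_i=h(e_i,\cdot)$, we have
$$\bar g^{-1}=g^{-1}-w\otimes w,\qquad dV_{\bar g}=N\,dV_g,\qquad d\log N=h(w,\cdot),\qquad\nabla_iw=\bar g^{-1}h_i .$$
Consequently
$$\nabla_iw+k(e_i,\cdot)^\sharp-k(e_i,w)w=\bar g^{-1}S_i,\qquad \sum_i|\bar g^{-1}S_i|_g^2\le|S|^2+|q|^2. \tag{5.2}$$

**Lemma 5.1** (Schoen–Yau identity). *For every $f$,*
$$\bar R+2\,\overline{\operatorname{div}}\,q-2|q|^2=|S|^2+2(\mu+J(w))+\Theta^2+2\big(w(\Theta)-\Theta\operatorname{tr}k\big).$$

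*Proof.* Put $a=d\log N$ and $b=k(w,\cdot)$, so that $q=a+b$. Commuting derivatives in $\operatorname{div}(\nabla_ww)$ gives
$$\bar\Delta\log N=|a|^2+|h|^2+\operatorname{Ric}(w,w)+w(H). \tag{5.3}$$
The Gauss equation $\bar R=R-2\operatorname{Ric}(w,w)+H^2-|h|^2$ then becomes
$$\bar R+2\,\overline{\operatorname{div}}\,a-2|a|^2=R+H^2+|h|^2+2w(H).$$
Direct computation gives
$$\overline{\operatorname{div}}\,b=(\operatorname{div}k)(w)+\langle h,k\rangle_{\bar g}+2\langle a,b\rangle-w(k(w,w))-Hk(w,w),$$
$$|k|_g^2=|k|_{\bar g}^2+2|b|^2+k(w,w)^2 .$$
Hence
$$\bar R+2\,\overline{\operatorname{div}}\,q-2|q|^2-|S|^2=R-|k|_g^2+2(\operatorname{div}k)(w)+(H-k(w,w))^2+2w(H-k(w,w)).$$
Now substitute $H-k(w,w)=\Theta-\operatorname{tr}k$. ∎

The next lemma shows that a suitable source adds $\operatorname{Div}F$ to the matter density, up to a quadratic error. The constant does not depend on $|\nabla f|$.

**Lemma 5.2.** *Let $Y=F(1,w)$, and suppose $\Theta=g(Y,w)+\sigma$ for a function $\sigma$. Put $\beta=q+g(Y,\cdot)$. Then, with an absolute constant $C_0$,*
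$$\begin{aligned}\bar R+2\,\overline{\operatorname{div}}\,\beta-\tfrac32|\beta|^2\ \ge\ &\tfrac14(|S|^2+|q|^2)+2(\mu+J(w))\\&+2(\operatorname{Div}F)(1,w)-C_0|F|^2+2\big(w(\sigma)-\sigma\operatorname{tr}k\big).\end{aligned}$$

*Proof.* Put $\alpha=g(Y,\cdot)$ and $\theta=\alpha(w)$, so that $Y=\bar g^{-1}\alpha+\theta w$. We compute $N^{-1}\operatorname{div}(NY)$ in two ways. Since $H+w(\log N)=\Theta-\operatorname{tr}k+q(w)$,
$$N^{-1}\operatorname{div}(NY)=\overline{\operatorname{div}}\,\alpha+w(\theta)+\theta\big(\Theta-\operatorname{tr}k+q(w)\big).$$
On the other hand, $NY=F(N,\nabla f)$ and $N^{-1}D_i(N,\nabla f)=q_i\,(1,w)+(0,\bar g^{-1}S_i)$. By (5.1) and (5.2),
$$N^{-1}\operatorname{div}(NY)=(\operatorname{Div}F)(1,w)+\langle q,\alpha\rangle+\theta q(w)+e,\qquad |e|\le|F|\,(|S|^2+|q|^2)^{1/2}.$$
The term $\theta q(w)$, which $|q|$ does not control, cancels between the two expressions. Solve for $w(\theta)-\theta\operatorname{tr}k$ and insert the result in Lemma 5.1:
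$$\begin{aligned}\bar R+2\,\overline{\operatorname{div}}\,\beta={}&|S|^2+2|q|^2+2\langle q,\alpha\rangle+2e+\sigma^2-\theta^2\\&+2\big(\mu+J(w)+(\operatorname{Div}F)(1,w)\big)+2\big(w(\sigma)-\sigma\operatorname{tr}k\big).\end{aligned}$$
Since $|\alpha|,|\theta|\le\sqrt2|F|$, Young's inequality finishes the proof. ∎

### 5.2 Existence of graphs

**Lemma 5.3.** *Let $g$ be a smooth complete one-ended metric satisfying (4.1).*

*(a) Let $B(x,w)$ be smooth on $\{|w|\le1\}$ and vanish for $x$ outside a compact set. Let $\zeta\ge0$ be a compactly supported cutoff equal to $1$ on that set. For each $\tau>0$ the equation*
$$H=B(x,w)+\tau\zeta f$$
*has a smooth solution $f=O_\infty(r^{5/2-n})$. There are $r_0$ and $C$, independent of $\tau$, such that $\operatorname{supp}\zeta\subset\{r<r_0\}$ and $|f|\le C$ on $\{r\ge r_0\}$.*

*(b) There is $s_n>0$ such that, for $a=1,\dots,n$, the equation $H=0$ has a smooth solution*
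$$f_a=s_nx^a+c\,\psi_a+O_\infty(r^{5/2-n}).$$
*Here $c$ is the constant in (4.1), and $\psi_a$ is homogeneous of degree $3-n$ and depends only on $n$ and $a$.*

*Proof.* Write $\mathcal Mf=NH=\bar g^{ij}\nabla_{ij}f$ and $\gamma=n-\frac32$.

*Approximate solution.* In (a) put $U=0$ and $s=0$. In (b) let $0\le s\le s_n$. If $\psi$ is homogeneous of degree $3-n$, then
$$\mathcal M(sx^a+c\psi)=c\Big(\Delta_\delta\psi-\tfrac{s^2}{1+s^2}\partial_a^2\psi+\Psi\Big)+O_\infty(r^{-\gamma-1}).$$
Here $\Psi$ is odd, homogeneous of degree $1-n$, and depends only on $n,a,s$. After a linear change of variables, making the bracket vanish amounts to inverting $\Delta_{S^{n-1}}-(n-3)$ on odd functions. This is possible for all $n\ge3$. Cut off $sx^a+c\psi$ inside a large sphere to obtain a global function $U$. For small $s_n$ we can arrange $|\nabla U|\le\frac14$.

*Barriers.* For $r\ge r_0$ let $b(r)=\int_r^\infty((t/r_0)^{2\gamma}-1)^{-1/2}dt$. Then
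$$b'(r_0)=-\infty,\qquad |b'|\ge(r_0/r)^\gamma,\qquad \frac{b''}{1+b'^2}=\frac{\gamma|b'|}r .$$
Let $\epsilon$ denote any quantity bounded by $Cs+o(1)$ as $r_0\to\infty$. The component of $\nabla(U\pm b)$ tangent to the coordinate spheres has size $\epsilon$. So for the graph of $U\pm b$,
$$\bar g^{-1}(dr,dr)\le\frac{1+\epsilon}{1+b'^2},\qquad \bar g^{ij}\nabla_{ij}r\ge\frac{n-1-\epsilon}r .$$
The coefficients $\bar g^{ij}$ differ from those for $U$ by $O(|b'|)$, and $\nabla^2U=O(r^{1-n})$. Hence, for $s_n$ small and $r_0$ large,
$$\pm\mathcal M(U\pm b)\le-(\tfrac12-\epsilon)\frac{|b'|}r+Cr^{-\gamma-1}<0 .$$

Consider a solution on $\{r\le R\}$ with boundary values $U$, where $R\ge2r_0$. On $\{r_0\le r\le R\}$, the function $\pm(f-U)-b$ has no interior maximum and no maximum at $r_0$. Thus $|f-U|\le b(r)-b(R)$ there. This also bounds the gradient on $\{r=R\}$. The maximum principle bounds $f$ on $\{r\le r_0\}$; in (a) we use that $\pm H\ge0$ wherever $\pm\tau f>\sup|B|$.

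*Gradient bound.* The following constants may depend on $\tau$ but not on $R$. Since $w(f)\ge0$ and $|\nabla_ww|_g\le|d\log N|$, equation (5.3) gives
$$\bar\Delta\log N\ge|d\log N|^2-C|d\log N|-C .$$
Also $\bar\Delta f=H/N$ and $\bar\Delta U=\bar g^{ij}\nabla_{ij}U-Hw(U)$ are bounded. At an interior maximum of $\log N+K(f-U)$, the quantity $y=|d(f-U)|_{\bar g}$ therefore satisfies $K^2y^2\le C(1+Ky+K)$. For large $K$ this forces $y\le\frac14$, and so $|w|_g=|df|_{\bar g}\le\frac12$ at that point. Hence $N$ is bounded independently of $R$.

*Conclusion.* The linearized equation has nonpositive zeroth-order coefficient. The continuity method [GT, Chapters 13 and 17] solves the Dirichlet problem, using the family $tB$, $0\le t\le1$, in (a) and the parameter $s$ in (b). Let $R\to\infty$. The limit has bounded gradient and satisfies $|f-U|\le b=O(r^{5/2-n})$. Scaled interior estimates give the decay of all derivatives. ∎

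### 5.3 A conformal lemma

For an AF metric $g$ and a one-form $\beta$, put
$$\mathfrak m(g,\beta)=\lim_{r\to\infty}\int_{S_r}(\partial_jg_{ij}-\partial_ig_{jj}+2\beta_i)\,\nu^i .$$
Thus $\mathfrak m(g,0)=2(n-1)|S^{n-1}|E$. In the next lemma, norms refer to $g$.

**Lemma 5.4.** *Let $g$ be smooth, complete and one-ended, with $g-\delta=O_\infty(r^{2-n})$, and let $\beta=O_\infty(r^{1-n})$. Let $W\ge0$ be smooth, and suppose $W$ and $R+2\operatorname{div}\beta$ are $O_\infty(r^{-n-1/2})$. Assume that, for some $\kappa\in C_c^\infty(M)$ and $t\le1$,*
$$R+2\operatorname{div}\beta-\tfrac32|\beta|^2+t\kappa^2-2|d\kappa|\ge W .$$
*Then there is a smooth $v>0$, tending to $1$ at infinity, such that $\tilde g=v^{4/(n-1)}g$ and $\tilde\kappa=v^{-2/(n-1)}\kappa$ satisfy*
$$\tilde R+\big(t+\tfrac1{n-1}\big)\tilde\kappa^2\ge2|d\tilde\kappa|_{\tilde g}, \tag{5.4}$$
$$0\le\mathfrak m(\tilde g,0)\le\mathfrak m(g,\beta)-\int_M(|dv|^2+Wv^2)\,dV_g. \tag{5.5}$$

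*Proof.* Let $\Pi=W+\frac32|\beta|^2-2\operatorname{div}\beta=O_\infty(r^{-n})$. The quadratic form of $-4\Delta+\Pi$ is
$$I(v)=\int\Big(4|dv|^2+4v\langle\beta,dv\rangle+(\tfrac32|\beta|^2+W)v^2\Big)\ge\int\Big(\tfrac43|dv|^2+Wv^2\Big).$$
For $a=n-\frac{17}8$, the operator $-4\Delta+\Pi:C^{2,\alpha}_{-a}\to C^{0,\alpha}_{-a-2}$ has index zero. Since $2a>n-2$, the inequality shows that it is injective. We can thus solve $4\Delta v=\Pi v$ with $v-1=O_\infty(r^{-a})$. Testing with the negative part of $v$ gives $v\ge0$, and the strong maximum principle gives $v>0$.

The conformal formulas read
$$v^{\frac4{n-1}}\tilde R=R-\Pi+\tfrac4{n-1}|d\log v|^2,\qquad 2v^{\frac4{n-1}}|d\tilde\kappa|_{\tilde g}\le2|d\kappa|+\tfrac4{n-1}|d\log v|^2+\tfrac{\kappa^2}{n-1}.$$
They give (5.4) and $\tilde R=O_\infty(r^{-n-1/2})$. Since $t\le1$, (5.4) implies the DEC for the data $(\tilde g,\tilde\kappa\tilde g/(n-1))$. By (PMT), $\mathfrak m(\tilde g,0)\ge0$.

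Finally, $\mathfrak m(\tilde g,0)=\mathfrak m(g,0)-4\lim\int_{S_r}\partial_rv$. Integrating $\operatorname{div}(4v\,dv+2v^2\beta)$ over $M$ shows that this equals $\mathfrak m(g,\beta)-I(v)$. ∎

### 5.4 The main estimate

Call a pair $(F,\chi)$ *admissible* if both are smooth and compactly supported, $\chi\ge0$, and
$$2(\operatorname{Div}F)(1,w)-C_0|F|^2\ge\chi\qquad\text{for all }w\in TM\text{ with }|w|\le1 .$$
The pair $(0,0)$ is admissible.

**Proposition 5.5.** *Let $(M,g,k)$ be standard with energy $E$, and let $(F,\chi)$ be admissible. There are smooth maps $f:M\to\mathbb R$, $Z:M\to\mathbb R^n$ and $\varphi:M\to[0,1]$, with $\varphi=1$ outside a compact set, such that for a constant $C=C(n)$:*
$$C^{-1}\bar g\le Z^*\delta\le C\bar g\quad\text{on }\operatorname{supp}\varphi, \tag{5.6}$$
$$\int_{\operatorname{supp}\varphi}\big(\chi+|S|^2+|q|^2+|\bar\nabla^2Z|_{\bar g}^2+|d\varphi|_{\bar g}^2\big)\,dV_{\bar g}\le CE, \tag{5.7}$$
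$$\int_M|d\varphi|_g\,dV_g\le CE^{\frac{n-1}{n-2}}. \tag{5.8}$$

*Proof.* **Step 1: the Jang graph.** By Lemma 5.3(a), solve
$$\Theta=g(F(1,w),w)+\sigma,\qquad \sigma=\tau\zeta f .$$
Since $w(f)\ge0$, the last term in Lemma 5.2 is at least $-C_1\tau|f|\mathbf 1_{\{r\le r_0\}}$, with $C_1$ independent of $\tau$.

Let $\eta>0$ be the minimum of $\mu-|J|$ on $\{r\le2r_0\}$. Let $\zeta_1$ be a cutoff supported in that set and equal to $1$ on $\{r\le r_0\}$. Put $\kappa=C_1(2\eta)^{-1/2}\tau\zeta_1f$. Then $\frac12\kappa^2+\eta\ge C_1\tau|f|$ on $\{r\le r_0\}$.

We have $|df|_{\bar g}\le1$, and $f$ is bounded on $\{r\ge r_0\}$ independently of $\tau$. So we can fix $\tau$ so small that $2|d\kappa|_{\bar g}\le\eta$. Lemma 5.2 now gives
$$\bar R+2\,\overline{\operatorname{div}}\,\beta-\tfrac32|\beta|^2+\tfrac12\kappa^2-2|d\kappa|\ge W_0:=\chi+\tfrac14(|S|^2+|q|^2).$$

At infinity, $df^2=O_\infty(r^{3-2n})$, $\beta=O_\infty(r^{2-2n})$ and $W_0=O_\infty(r^{1-2n})$. In particular $\mathfrak m(\bar g,\beta)=\mathfrak m(g,0)$. Lemma 5.4 with $t=\frac12$ yields $v_0$, $\tilde g=v_0^{4/(n-1)}\bar g$ and $\tilde\kappa$ such that
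$$\tilde R+\tilde\kappa^2\ge2|d\tilde\kappa|_{\tilde g},\qquad\int(|dv_0|^2_{\bar g}+W_0v_0^2)\,dV_{\bar g}\le CE. \tag{5.9}$$
The equation for $v_0$ gives $\Delta_\delta v_0=O_\infty(r^{-n-1/2})$. Hence $v_0=1+c'r^{2-n}+O_\infty(r^{3/2-n})$, and $\tilde g$ satisfies (4.1) with some constant $\tilde c$. By (5.5), $0\le\tilde c\le CE$.

**Step 2: coordinates.** Apply Lemma 5.3(b) to $\tilde g$, obtaining functions $f_a$. Put
$$Z^a=f_a/s_n,\qquad g_a=\tilde g+df_a^2,\qquad N_a=(1+|df_a|^2_{\tilde g})^{1/2},\qquad\beta_a=d\log N_a .$$
Lemma 5.1 with $k=0$ gives
$$R_{g_a}+2\operatorname{div}_{g_a}\beta_a-2|\beta_a|_{g_a}^2=\tilde R+W_a,\qquad W_a:=N_a^{-2}|\tilde\nabla^2f_a|^2_{g_a}.$$
Since $g_a\ge\tilde g$, Lemma 5.4 applies to $(g_a,\beta_a,\tilde\kappa,W_a)$ with $t=1$, after a linear change of coordinates at infinity.

Only the homogeneous terms of degree $2-n$ in $g_a$, and of degree $1-n$ in $\beta_a$, contribute to $\mathfrak m(g_a,\beta_a)$. These terms equal $\tilde c$ times tensors that depend only on $n$ and $a$. Hence $|\mathfrak m(g_a,\beta_a)|\le C\tilde c\le CE$. We obtain functions $v_a\to1$ with
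$$\int(|dv_a|_{g_a}^2+W_av_a^2)\,dV_{g_a}\le CE. \tag{5.10}$$

**Step 3: the cutoff.** Consider the vector-valued function
$$\Phi=\Big(\big(\langle dZ^a,dZ^b\rangle_{\tilde g}-\delta^{ab}\big)_{a,b},\ v_0-1,\ v_1-1,\dots,v_n-1\Big),$$
which tends to zero at infinity. On $G=\{|\Phi|<\frac12\}$, the metrics $\bar g$, $\tilde g$, $g_a$ and $Z^*\delta$ are equivalent with constants depending only on $n$. There the connections of $\bar g$ and $\tilde g$ differ by $O(|dv_0|)$. So (5.9) and (5.10) give
$$\int_G\big(W_0+|\bar\nabla^2Z|^2_{\bar g}+|d\Phi|^2_{\bar g}\big)\,dV_{\bar g}\le CE. \tag{5.11}$$

The Sobolev inequality $\|\psi\|_{2n/(n-2)}\le C(n)\|d\psi\|_2$ holds in $(G,\bar g)$ for $\psi\in C_c^\infty(G)$, even though $Z$ need not be injective. To see this, note that $Z|_G$ is a local diffeomorphism, and define
$$\Psi(y)=\Big(\sum_{Z(x)=y}\psi(x)^2\Big)^{1/2}.$$
This function is Lipschitz and compactly supported on $\mathbb R^n$. It satisfies $|d\Psi|^2\le C\sum|d\psi|^2_{\bar g}$ and $\Psi^{2n/(n-2)}\ge\sum|\psi|^{2n/(n-2)}$. So the Euclidean Sobolev inequality for $\Psi$ gives the claim.

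Take $\psi$ to be a fixed function of $|\Phi|$, equal to $1$ on $T=\{\frac15\le|\Phi|\le\frac14\}$ and supported in the compact set $\{\frac1{10}\le|\Phi|\le\frac13\}$. By (5.11), $\operatorname{vol}_{\bar g}T\le CE^{n/(n-2)}$.

Let $\varphi$ be a fixed smooth function of $|\Phi|$, equal to $1$ for $|\Phi|\le\frac15$ and to $0$ for $|\Phi|\ge\frac14$. Then (5.6) and (5.7) hold. Since $|d\varphi|_g\le N|d\varphi|_{\bar g}$,
$$\int_M|d\varphi|_g\,dV_g\le\int_T|d\varphi|_{\bar g}\,dV_{\bar g}\le CE^{\frac12}E^{\frac n{2(n-2)}},$$
which is (5.8). ∎

## 6. Proof of Theorem B and Corollary D

**Lemma 6.1.** *Suppose $\mathbb V|_\Omega$ has no nonzero parallel causal section. Then there are smooth $F$ and $\chi\ge0$, compactly supported in the interior of $\Omega$, with $\chi\not\equiv0$ and*
$$(\operatorname{Div}F)(1,w)\ge\chi\quad\text{for all }|w|\le1,\qquad |F|+|\operatorname{Div}F|\le C\chi .$$

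*Proof.* Let $d$ be the distance to $\partial\Omega$, and put $\Omega_s=\{d>s\}$. For small $s>0$ this set is connected. The dimension of its space of parallel sections is monotone in $s$, so it is constant for small $s$. Choose $s$ so small that $d$ is smooth on $\{d\le5s\}$ and every parallel section on $\Omega_{2s}$ extends to $\Omega$.

Let $\mathcal P$ be the space of these sections. Their values form a spacelike subbundle, whose orthogonal complement is Lorentzian. So there is a smooth section $\xi$ of $\mathbb V^*$ that annihilates $\mathcal P$ and satisfies $\xi(1,w)\ge2$ for $|w|\le1$.

Let $\chi$ be a smooth nondecreasing function of $d$, equal to $0$ for $d\le s$ and to $1$ for $d\ge2s$. In the collar, solve the linear ODE
$$D_{\nabla d}\,\omega+(\Delta d)\,\omega=\chi\xi,\qquad\omega=0\text{ for }d\le s,$$
for a section $\omega$ of $\mathbb V^*$. Then $\operatorname{Div}(\nabla d\otimes\omega)=\chi\xi$. Since $\chi$ is monotone, $|\omega|\le C\chi$. Let $F_1$ be $\nabla d\otimes\omega$, cut off between $d=3s$ and $d=4s$.

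The section $\xi'=\chi\xi-\operatorname{Div}F_1$ is compactly supported in $\Omega_{2s}$. By (5.1), $\int\xi'(V)=0$ for all $V\in\mathcal P$.

Suppose a finite $\mathbb V$-valued measure on $\Omega_{2s}$ annihilates $\operatorname{Div}F_2$ for every smooth compactly supported $F_2$. Then it solves $DV=0$ in distributions, so it is smooth and lies in $\mathcal P$. It therefore annihilates $\xi'$. By Hahn–Banach there is a smooth $F_2$, compactly supported in $\Omega_{2s}$, with $|\operatorname{Div}F_2-\xi'|\le\frac12$. Since $\chi=1$ on $\Omega_{2s}$, the field $F=F_1+F_2$ has the required properties. ∎

*Proof of Theorem B.* Suppose no constant $c(\Omega)$ works. We show that $\Omega$ is pp-wave data.

By Proposition 4.1 there are standard data $(M_j,g_j,k_j)$, converging on $\Omega$ to $(g,k)$ in the sense stated there, with
$$E_j^{\frac{n-1}{n-2}}/A_j\to0. \tag{6.1}$$
The areas $A_j$ are bounded, so $E_j\to0$. In the interior of $\Omega$, the convergence holds in particular in $C^1_{\rm loc}\times C^0_{\rm loc}$.

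**Step 1: for any admissible pairs, the cutoffs $\varphi_j$ of Proposition 5.5 tend to $1$ in $W^{1,1}(\Omega)$.**

Let $t_j$ be the mean value of $1-\varphi_j$ on $\Omega$. Consider the compactly supported function equal to $t_j$ on $\Omega$ and to $1-\varphi_j$ outside. By the Poincaré and trace inequalities on $\Omega$, its total variation is at most $C(\Omega)\int_{M_j}|d\varphi_j|_{g_j}\,dV_{g_j}$. Its superlevel sets at heights below $t_j$ contain $\Omega$. The coarea formula and (5.8) therefore give
$$t_jA_j\le C(\Omega)\,E_j^{\frac{n-1}{n-2}} .$$
By (6.1), $t_j\to0$. Together with (5.8), this proves the claim.

**Step 2: $\Omega$ has a nonzero parallel causal section $V$.**

Suppose not, and take $F$ and $\chi$ from Lemma 6.1. Replacing $(g,k)$ by $(g_j,k_j)$ changes $\operatorname{Div}F$ by $o(1)|F|$, and changes the unit balls by $o(1)$. Because $|F|+|\operatorname{Div}F|\le C\chi$, there is a fixed small $t>0$ such that $(tF,t\chi)$ is admissible for $(g_j,k_j)$ for all large $j$. Since $dV_{\bar g_j}\ge dV_{g_j}$, (5.7) gives $\int\varphi_j\chi\,dV_{g_j}\to0$. This contradicts Step 1.

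From now on we use Proposition 5.5 with the pair $(0,0)$. Let $e_j$ be the integrand of (5.7) on $\operatorname{supp}\varphi_j$, and zero elsewhere. Then
$$\int_\Omega(e_j+e_j^{1/2})\,dV_{g_j}\to0. \tag{6.2}$$

**Step 3: the fields $w_j$ converge to a parallel line.**

By (5.2), (6.2) and Step 1, the vector fields $\varphi_jw_j$ are bounded in $W^{1,1}_{\rm loc}$ on the interior of $\Omega$. A subsequence converges almost everywhere to a field $w$ with $|w|\le1$ and
$$\nabla_iw=-k(e_i,\cdot)^\sharp+k(e_i,w)w$$
in distributions. Thus $w$ is locally Lipschitz, and hence smooth. The equation says that $D_i(1,w)=k(e_i,w)\,(1,w)$. So the line bundle $L=\mathbb R\,(1,w)$ is parallel. It is either timelike everywhere or null everywhere.

**Step 4: $\mathbf R$ has norm zero with respect to $g^{-1}-w\otimes w$.**

Let $\mathbf R_j$ be the Gauss tensor of $(g_j,k_j)$. Then $\mathbf R_j\to\mathbf R$ in $L^1_{\rm loc}$. We drop the index $j$ on quantities attached to the Jang graph, and take norms with $\bar g$. The Gauss equation for the graph, with $h=S-k_j$, gives locally
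$$|\overline{\mathrm{Rm}}-\mathbf R_j|\le C(|S|+|S|^2). \tag{6.3}$$

Fix a cutoff $\eta\ge0$ compactly supported in the interior of $\Omega$, and put $\mathbf T=\eta\mathbf R$. The Christoffel symbols of $\bar g$ and $g_j$ differ by $w_j\otimes h$. Hence $|\bar\nabla\mathbf T|\le C(1+|S|)$. On $\operatorname{supp}\eta$ we also have $|d\log N|\le C+|q|$. Consider
$$I_j=\sum_a\int\varphi_j\,\big\langle\overline{\mathrm{Rm}}(\cdot,\cdot,\cdot,\bar\nabla Z^a),\ \mathbf T(\cdot,\cdot,\cdot,\bar\nabla Z^a)\big\rangle\,N^{-1}dV_{\bar g}.$$
By the Ricci identity, the first factor is an antisymmetrized derivative of $\bar\nabla^2Z^a$. Integrate by parts once, and use (5.6) and $N^{-1}dV_{\bar g}=dV_{g_j}$:
$$|I_j|\le C\int_{\operatorname{supp}\eta\,\cap\,\operatorname{supp}\varphi_j}|\bar\nabla^2Z|\big(1+|S|+|q|+|\bar\nabla^2Z|+|d\varphi_j|\big)\,dV_{g_j}.$$
This tends to zero by (6.2). On the other hand, (5.6), (6.2) and (6.3) give
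$$I_j\ge C^{-1}\int\varphi_j\,\eta\,|\mathbf R|^2_{\bar g}\,dV_{g_j}-o(1).$$
Now $\bar g^{-1}=g_j^{-1}-w_j\otimes w_j$ converges boundedly and in measure to $g^{-1}-w\otimes w$. The claim follows.

**Step 5: conclusion.**

If $L$ is timelike, its future unit section is parallel, and Step 4 says that $\mathbf R=0$.

If $L$ is null, Step 4 says that $\mathbf R$ restricts to zero on $w^\perp$. It remains to find a parallel section of $L$. If the section $V$ of Step 2 lies in $L$, we are done. Otherwise $V$ lies in $L$ nowhere. Two non-proportional causal vectors are never orthogonal, so there is a unique section $\ell$ of $L$ with $\langle\ell,V\rangle=-1$. This section is parallel.

Parallel sections extend smoothly to $\partial\Omega$ by parallel transport. So in both cases $\Omega$ is pp-wave data. ∎

*Proof of Corollary D.* Exhaust a component of $M\setminus\Sigma$ by compact connected smooth domains $\Omega_i$. Then $M$ is an extension of each $\Omega_i$, with $m(M)=0$ and positive enclosing area. By Theorem B, each $\Omega_i$ carries a pair $(N_i,X_i)$ as in the definition of pp-wave data.

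Normalize $N_i=1$ at a fixed point. A subsequence converges locally smoothly to a nonzero parallel causal pair $(N,X)$. The curvature condition says that $\mathbf R$ has norm zero with respect to $g^{-1}-N_i^{-2}X_i\otimes X_i$, and this passes to the limit. ∎

## 7. Proof of Theorem C

The idea is to keep the slice fixed near $p$ and bend it, far away, into a frame in which the wave is strongly redshifted.

**Step 1: local normal form.** We claim that near $p$ the data are induced on a graph $v=v_1(u,y)$, with $y\in\mathbb R^2$, in a spacetime
$$\mathbf g=2\,du\,dv+Q(u,y)\,du^2+|dy|^2,\qquad\Delta_yQ\le0. \tag{7.1}$$
In the flat case take $Q=0$.

In the null case write $X^\flat=du$ and choose flat coordinates $y$ on the leaves. Then (1.3) has the form (7.1) plus a term $2\beta_a(u,y)\,dy^a du$. The only possibly nonzero components of its Einstein tensor are $G_{uu}$ and $G_{ua}=\frac12\partial_b(\partial_a\beta_b-\partial_b\beta_a)$.

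Let $\mathbf n$ be the unit normal of the slice. By the DEC, the covector $G(\mathbf n,\cdot)$ is causal or zero. It annihilates the null vector $\partial_v$, so it is a multiple of $du$. Hence $G_{ua}=0$, and $\partial_1\beta_2-\partial_2\beta_1$ depends only on $u$. A $u$-dependent rotation of $y$ and a shift of $v$ by a function of $(u,y)$ now remove $\beta$. Then $G=-\frac12\Delta_yQ\,du^2$, so $\Delta_yQ\le0$. This proves the claim.

Place $p$ at the origin. After shifting $v$ by a multiple of $u$, we may assume $Q(0,0)=0$. Any graph $v=v(u,y)$ in (7.1) has induced metric
$$\mathcal D\,du^2+|dy+v_y\,du|^2,\qquad\mathcal D=Q+2v_u-|v_y|^2. \tag{7.2}$$
Where $\mathcal D>0$, the graph is spacelike and satisfies the DEC.

**Step 2: extending the wave and the slice.** For small $|u|$ put $Q_1=\chi_0(y)Q+C\,\Gamma(y)$, where $\chi_0$ is a cutoff equal to $1$ near $0$. Here $\Gamma$ is radial and superharmonic, vanishes near $0$, satisfies $\Delta\Gamma\le-1$ on $\operatorname{supp}d\chi_0$, and is harmonic for large $|y|$. For large $C$, the function $Q_1$ is superharmonic in $y$ on all of $\mathbb R^2$. It equals $Q$ near the origin and $c_1-c_2\log|y|$ for large $|y|$.

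Let $\chi(y)$ and $\vartheta(u)$ be cutoffs equal to $1$ near $0$. Choose their supports so small that $2\partial_uv_1-|\partial_yv_1|^2>|Q_1|$ on the product of the supports. For a constant $K\ge0$ put
$$v_2=Ku+\vartheta(u)\chi(y)\big(v_1-u|y|^2-Ku\big).$$
At $u=0$,
$$\partial_uv_2+|y|^2=\chi\,\partial_uv_1+(1-\chi)(K+|y|^2),\qquad\partial_yv_2=\partial_y(\chi v_1).$$
For large $K$ it follows that, at $u=0$,
$$2\partial_uv_2+2|y|^2-|\partial_yv_2|^2-|Q_1|\ge c\,(1+|y|^2) \tag{7.3}$$
with $c>0$. Indeed, the left side is positive on a fixed neighborhood of $\{\chi=1\}$ for every $K\ge0$, and elsewhere $1-\chi$ is bounded below. Fix such a $K$. After decreasing $c$, (7.3) holds for $|u|\le2u_0$ whenever $u_0$ is small.

Redefine $Q=\vartheta_0(u)Q_1$, where $\vartheta_0$ is a cutoff equal to $1$ near $0$ and supported in $[-u_0,u_0]$. Now (7.1) is defined on all of $\mathbb R^4$.

**Step 3: bending.** Choose two auxiliary functions.

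* Let $b(u)$ be odd and compactly supported, with $b=u$ for $|u|\le u_0$, $b'\le1$, $|b|\le2u_0$, and $b'\le0$ for $|u|\ge2u_0$.
* Let $\rho(y)\ge0$ be radial, nonincreasing and compactly supported, with $\rho=1-|y|^2$ for $|y|\le\frac12$.

For large $\lambda$ consider the graph
$$v=v_2+\lambda^2\big(u-b(u)\rho(y/\lambda)\big).$$
It equals $v_1$ on a neighborhood of $p$ that does not depend on $\lambda$. We estimate $\mathcal D$ for $|y|\le R_1\lambda$, where $R_1$ is any fixed number.

*If $|u|\le2u_0$ and $|y|\le\lambda/2$,* then $\partial_u(v-v_2)\ge|y|^2$ and $|\partial_y(v-v_2)|\le4u_0|y|$. For small $u_0$, (7.3) gives $\mathcal D\ge\frac c2(1+|y|^2)$.

*Otherwise,* $\partial_u(v-v_2)\ge\lambda^2/4$ and $|\partial_y(v-v_2)|\le Cu_0\lambda$. Also $|Q|=O(\log\lambda)$ and $dv_2$ is bounded. For small $u_0$ and large $\lambda$, we get $\mathcal D\ge\lambda^2/4$.

Fix such a $u_0$. In both cases $\mathcal D\ge c'(1+|v_y|^2)$. By (7.2), the induced metric satisfies
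$$g_\lambda\ge c''(du^2+|dy|^2), \tag{7.4}$$
with $c''>0$ independent of $\lambda$.

**Step 4: the end.** Put $y=\lambda y'$, $v=\lambda^2v'$ and $x=(\sqrt2u,y')$. Then
$$\lambda^{-2}\mathbf g=2\,du\,dv'+\lambda^{-2}Q(u,\lambda y')\,du^2+|dy'|^2 .$$
Outside a fixed large ball $\{|x|\le R_0\}$, the graph is $v'=(1+K\lambda^{-2})u$. On the annulus $\{R_0\le|x|\le4R_0\}$, $|y'|$ is bounded below on the support of $Q$. So there the rescaled data differ from $(\delta,0)$ by $O(\lambda^{-2}\log\lambda)$ in every $C^l$ norm.

Interpolate to $(\delta,0)$ across $\{2R_0<|x|<3R_0\}$, and apply Lemma 2.1 at scale $R_0$. This produces smooth complete AF data on $\mathbb R^3$ with the DEC and mass $O(\lambda^{-2}\log\lambda)$. Scaling back, we obtain data $M_\lambda$ with
$$m(M_\lambda)=O(\lambda^{-1}\log\lambda)\longrightarrow0 .$$
They contain a fixed neighborhood of $p$. After decreasing $c''$, they satisfy (7.4) everywhere.

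**Step 5: small balls are outer-minimizing.** Choose a small ball $B_{r_1}(p)$ inside the fixed neighborhood, in which the geodesic spheres about $p$ are strictly convex. Extend its normal coordinates to a diffeomorphism $\Xi$ of $\mathbb R^3$ that is linear in $(u,y)$ outside a compact set. For $r<r_1$ define
$$\pi=\exp_p\big(r\,\Xi/|\Xi|\big):M_\lambda\setminus B_r(p)\to\partial B_r(p).$$
By convexity, $d\pi$ is a strict contraction on $B_{r_1}\setminus\overline{B_r}$. Outside $B_{r_1}$, (7.4) gives $|d\pi|\le Cr$ with $C$ independent of $\lambda$. The map $\pi$ has degree one on every enclosing surface.

So if $Cr<1$, the sphere $\partial B_r(p)$ is strictly outer-minimizing in every $M_\lambda$. Hence $m_{\rm OM}(B_r(p))=0$. ∎

## References

[ABKK] B. Allen, E. Bryden, D. Kazaras, M. Khuri, *Proof of the spacetime Penrose inequality with suboptimal constant in the asymptotically flat and asymptotically hyperboloidal regimes*, preprint, 2025.

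[AKMS] L. Andersson, M. Khuri, M. Mars, W. Simon, *Spacetime Bartnik mass positivity and temporal monotonicity for black holes*, arXiv:2606.07781.

[B1] R. Bartnik, *New definition of quasilocal mass*, Phys. Rev. Lett. 62 (1989).

[B2] R. Bartnik, *Energy in general relativity*, Tsing Hua Lectures on Geometry and Analysis, International Press, 1997.

[B3] R. Bartnik, *Mass and 3-metrics of non-negative scalar curvature*, Proc. ICM 2002, arXiv:math/0304259.

[Br] H. Bray, *Proof of the Riemannian Penrose inequality using the positive mass theorem*, J. Differential Geom. 59 (2001).

[BW] S. Brendle, Y. Wang, *On the spacetime positive energy theorem in arbitrary dimension*, arXiv:2604.18561.

[CS] J. Corvino, R. Schoen, *On the asymptotics for the vacuum Einstein constraint equations*, J. Differential Geom. 73 (2006).

[DS] C. Dong, A. Song, *Stability of Euclidean 3-space for the positive mass theorem*, Invent. Math. 239 (2025).

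[EHLS] M. Eichmair, L.-H. Huang, D. A. Lee, R. Schoen, *The spacetime positive mass theorem in dimensions less than eight*, J. Eur. Math. Soc. 18 (2016).

[GT] D. Gilbarg, N. Trudinger, *Elliptic Partial Differential Equations of Second Order*, Springer, 2001.

[HH] S. Hirsch, L.-H. Huang, *Monotonicity of causal Killing vectors and geometry of ADM mass minimizers*, arXiv:2510.10306.

[HI] G. Huisken, T. Ilmanen, *The inverse mean curvature flow and the Riemannian Penrose inequality*, J. Differential Geom. 59 (2001).

[HKLZ] S. Hirsch, M. Khuri, M. Lesourd, Y. Zhang, *The hyperboloidal and spacetime positive mass theorem in all dimensions*, arXiv:2604.24746.

[HL] L.-H. Huang, D. A. Lee, *Bartnik mass minimizing initial data sets and improvability of the dominant energy scalar*, arXiv:2007.00593.

[HZ] S. Hirsch, Y. Zhang, *Initial data sets with vanishing mass are contained in pp-wave spacetimes*, preprint, 2024.

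[JW] H. C. Jang, A. F. Wood, *A spacetime positive mass theorem with corners via mollification*, arXiv:2607.19320.

[KKL] D. Kazaras, M. Khuri, M. Lin, *The positive mass theorem for creased initial data*, arXiv:2508.17585.

[LUY] M. Lesourd, R. Unger, S.-T. Yau, *The positive mass theorem with arbitrary ends*, J. Differential Geom. (2024).

[Mc] S. McCormick, *An overview of Bartnik's quasi-local mass*, arXiv:2401.05128.

[O] OpenAI, *The spacetime Penrose inequality and enclosing area*, preprint, 2026, github.com/openai/math.

[SY] R. Schoen, S.-T. Yau, *Proof of the positive mass theorem II*, Comm. Math. Phys. 79 (1981).

[Sz] L. Szabados, *Quasi-local energy-momentum and angular momentum in general relativity*, Living Rev. Relativ. 12 (2009).

[T] T.-Y. Tsang, *On a spacetime positive mass theorem with corners*, arXiv:2109.11070.

[WZ] G. Wang, Y. Zhang, *Stability of the Riemannian positive mass theorem in all dimensions*, arXiv:2609.01540.
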